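\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\df}{def}

\theoremstyle{plain}
\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylemma}[mythm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[mythm]{Definition}

\begin{document}
\title{On the Sharp Asymptotics of Interactive Channel Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Interactive coding, the task for which Schulman invented tree codes, asks two parties to hold a conversation over a noisy channel. The best possible rate is the interactive capacity of the channel. We study it in the standard setting, where the conversation alternates bit by bit and its simulation has a predetermined speaking order. Our main result is that the interactive capacity of the binary symmetric channel with crossover probability $\eps$ is
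\[ 1-\sqrt{2\eps}+O(\eps^{0.51}). \]
Thus sending one parity bit every $\sqrt{2/\eps}$ rounds is optimal, leading constant included. The converse shows that every efficient simulation is locally an online encoding with an online inverse, and then finds the exact price at which such an encoding notices an error. The method yields two more theorems. Interactive capacity is strictly below Shannon capacity for every channel of positive dispersion, and in particular for the binary symmetric channel at every noise level. Against adversarial errors, the optimal deterministic rate is $1-\Theta(\sqrt{\eps\log(1/\eps)})$, which is the rate attained with tree codes.
\end{abstract}

\section{Introduction}
\subsection{Interactive Coding and Tree Codes}
An alternating protocol is a walk down a binary tree. Alice holds a pointer to one child at each node of even depth, and Bob holds one at each node of odd depth. Over a noiseless channel they take turns announcing their pointers, and after $n$ rounds both know the first $n$ steps of the resulting path. A coding scheme accomplishes the same with $N$ uses of a noisy channel, and its rate is $n/N$. Block codes do not solve this problem, since neither party knows what it will say next until it hears from the other. Schulman \cite{sch92,sch96} showed that a constant rate is nevertheless possible, and introduced tree codes to attain one deterministically.

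Much of the later work sought to make tree codes usable. Cohen, Haeupler and Schulman \cite{chs} constructed them over polylogarithmic alphabets, and Narayanan and Weidner \cite{nw} decoded that construction from a polynomially small fraction of errors. Recently Dittmer and Ostrovsky \cite{do} and Wang \cite{wang} constructed asymptotically good tree codes, in the latter case with an efficient decoder. We take up the question behind these constructions: what rate does a noisy channel permit?

The supremum of the rates achievable with vanishing failure probability over a channel $V$ is its \textit{interactive capacity} $C_I(V)$. It is at most the Shannon capacity $C(V)$. Throughout, as in \cite{kr}, a scheme may use any speaking order provided that the order is fixed in advance. We do not treat schemes that choose the order adaptively.

\subsection{The Capacity of the Binary Symmetric Channel}
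Write $C_I(\eps)$ for the interactive capacity of the channel that flips each bit independently with probability $\eps$. Kol and Raz \cite{kr} proved $C_I(\eps)\geq 1-O(\sqrt{\eps\log(1/\eps)})$. Haeupler \cite{hae} improved this to $1-O(\sqrt\eps)$ and conjectured that $\sqrt\eps$ is the right order. His heuristic was that a check every $L$ rounds costs a $1/L$ fraction of the communication, while each error spoils about $L/2$ rounds. We show that this heuristic is exact: to first order, the loss in rate is $\min_L(1/L+\eps L/2)$.

\begin{mythm}\label{thm_main}
As $\eps\to0$,
\[ 1-\sqrt{2\eps}-O\big(\eps^{2/3}\log(1/\eps)\big)\ \leq\ C_I(\eps)\ \leq\ 1-\sqrt{2\eps}+O(\eps^{0.51}). \]
The lower bound is attained by a polynomial time scheme with private randomness. The upper bound holds even with shared randomness.
\end{mythm}

The difficulty lies in the upper bound. A scheme need not have recognizable check bits. It may spread its redundancy thinly, react to weak evidence of an error, or transmit information about pointers long before they are reached. All of this has to be accounted for without losing a constant factor. The proof has three parts.\\

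\noindent\textbf{Measuring Progress:} Choose the pointers at random, and consider an observer who sees the channel. We assign a potential to the observer's knowledge, which must grow from $0$ to about $n$. At no cost in potential, we can show the observer enough of the path that it knows almost nothing about the subtree still to be explored. The scheme then splits into short windows, each starting from a nearly fresh instance.\\

\noindent\textbf{Efficient Schemes are Online Codes:} If a window wastes little in the absence of noise, then its first $t$ bits nearly determine the first $t$ steps of the path, and conversely. So the window behaves like a tree code of rate close to $1$. One flipped bit sends the parties down different branches, and all they say is lost until one of them notices.\\

\noindent\textbf{The Price of Noticing an Error:} If the scheme spends $\rho$ bits of redundancy in the rounds following a flip, then with probability about $1-\rho$ or more, neither party has seen anything unusual (Lemma \ref{lem_overlap}). A parity check meets this bound with equality. Summing it over the first $\sqrt{2/\eps}$ rounds after each possible flip gives the theorem.

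\subsection{A Gap at Every Noise Level}
Ben-Yishai, Kim, Ordentlich and Shayevitz \cite{bkos} showed that $C_I(V)$ is at least a universal constant times $C(V)$ for binary memoryless symmetric channels. They asked for a nontrivial upper bound on the ratio for a fixed channel, away from the limit of small noise, noting that this is open even for the binary symmetric channel. We prove a strict gap whenever the channel has positive \textit{dispersion}, meaning that the information delivered by an optimal use of it has nonzero variance (see \S\ref{sec_gap}).

\begin{mythm}\label{thm_gap}
Every discrete memoryless channel $V$ of positive dispersion has $C_I(V)<C(V)$, even with noiseless feedback. This includes every binary input channel with $0<C(V)<1$, and so the binary symmetric channel for every $0<\eps<1/2$.
\end{mythm}

The reason is that the path uses the two parties' pointers in equal numbers. The amounts of information delivered in the two directions, on the other hand, drift apart like a random walk, and the surplus cannot be saved for later.

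\subsection{The Rate of Deterministic Schemes}
The main use of tree codes is in deterministic schemes that withstand every pattern of $\eps N$ flips. Let $C_{\det}(\eps)$ be the optimal rate of such schemes. Using a variant of tree codes, Cohen and Samocha \cite{cs} proved $C_{\det}(\eps)\geq1-O(\sqrt{\eps\log(1/\eps)})$. We prove the converse by applying a sphere packing argument to the online code inside an arbitrary scheme.

\begin{mythm}\label{thm_det}
As $\eps\to0$, $C_{\det}(\eps)=1-\Theta\big(\sqrt{\eps\log(1/\eps)}\big)$.
\end{mythm}

With private randomness, rate $1-O(\sqrt{\eps\log\log(1/\eps)})$ is achievable against adversarial errors \cite{hae}. Theorem \ref{thm_det} therefore shows that no construction of tree codes can derandomize interactive coding without losing rate.

\subsection{Related Work}
Kol and Raz \cite{kr} proved an upper bound of $1-\Omega(\sqrt{\eps\log(1/\eps)})$ for a pointer chasing problem with long messages. As explained in \cite{hae}, this bound relies on the speaking order of that problem and fails for alternating protocols. In particular it does not give Theorem \ref{thm_det}, although the expressions agree. Efremenko, Kol, Paramonov and Saxena \cite{ekps} showed that over large alphabets, protocols with arbitrary speaking orders force a rate bounded away from $1$. In the other direction, rates much closer to Shannon's are possible when messages are long \cite{hv} or feedback is available \cite{gh}. Gelles et al.\ \cite{ghkrw} used tree codes to approach rate $1$ deterministically under random noise.

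Several of our tools have earlier sources. Following an observer's knowledge of a pointer chasing instance is the approach of \cite{kr,ekps}. Revealing coordinates to restore near uniformity also underlies lifting theorems \cite{gpw}. Lemma \ref{lem_overlap} adapts the cut-and-paste argument of Bar-Yossef, Jayram, Kumar and Sivakumar \cite{bjks}. Our scheme signals errors by a rare escape sequence, as in \cite{gh}, and uses the recursive checking of \cite{sch92,kr}.

\subsection{Organization}
In \S\ref{sec_states} we define the potential and prove the structure lemma for efficient windows. The two bounds of Theorem \ref{thm_main} are proved in \S\ref{sec_converse} and \S\ref{sec_scheme}. Theorems \ref{thm_gap} and \ref{thm_det} are proved in \S\ref{sec_gap} and \S\ref{sec_det}, each of which depends only on \S\ref{sec_states}.

\section{Pointer Chasing and Online Encodings}\label{sec_states}
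\subsection{Preliminaries}
Logarithms are to base $2$, $h$ is the binary entropy function and $z^+=\max(z,0)$. The first $t$ symbols of a string $S$ are $S_{\leq t}$. Nodes of the infinite binary tree are bit strings, and $|v|$ is the depth of $v$. Alice's input $x$ assigns a bit, called a pointer, to every node of even depth, and Bob's input $y$ does the same at odd depths. Following the pointers from the root gives the path.

\begin{mydef}(\textit{Schemes and Capacities})
A scheme for depth $n$ reads only the pointers at depths less than $n$ and uses the channel $N$ times. The sender in each round is fixed in advance. The letter sent depends on the sender's input, its randomness and the outputs it has received (with feedback, all earlier outputs). The scheme fails unless both parties output the first $n$ steps of the path.

The capacity $C_I(V)$ is the supremum of $\lim n/N$ over sequences of schemes with $n\to\infty$ whose worst case failure probability tends to $0$. The capacity $C_{\det}(\eps)$ is defined likewise, for deterministic binary schemes that succeed on every input under every pattern of at most $\eps N$ flips.
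\end{mydef}

In the upper bounds all pointers are independent and uniform. By averaging we may fix the randomness of the scheme, so the parties are deterministic.

The \textit{deficiency} of a random string $S\in\{0,1\}^j$ is $\df(S)=j-H(S)$, its relative entropy from uniform. Likewise $\df(S\mid T)=j-H(S\mid T)$. In our infinite strings, all but finitely many bits are uniform and independent of everything else, so their deficiency is defined by truncation. We use the identities
\[ \df(S,S')=\df(S)+\df(S'\mid S),\qquad \df(S\mid T)=\df(S)+I(S;T), \]
and the fact that a map taking the uniform distribution to the uniform distribution does not increase deficiency. By data processing we also have
\begin{equation}\label{eq_fixed}
\df(S)\geq pj-1\quad\text{if $j$ given bits of $S$ take given values with probability $p$.}
\end{equation}

\subsection{States}
\begin{mydef}(\textit{States})
A state is a product distribution on $(x,y)$ together with a node $v$ through which the path passes with probability $1$. Let $X,Y$ be the restrictions of $x,y$ to the subtree of $v$, and let $P$ be the path from $v$ onwards. Put
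\[ \Lambda_A=\df(X),\quad \Lambda_B=\df(Y),\quad \Lambda=\Lambda_A+\Lambda_B,\quad D=\df(P),\quad W=\Lambda-D. \]
\end{mydef}

Within a state, nodes and depths are measured from $v$. The pair $(X,Y)$ is equivalent to $P$ together with the pointers off $P$. Hence the \textit{waste} $W\geq0$ is the deficiency of the off-path pointers given $P$. Suppose that for each value of $P$, an event $F$ forces $j$ given off-path pointers to take given values. Applying \eqref{eq_fixed} for each value of $P$ gives
\begin{equation}\label{eq_waste}
W\geq j\Pr[F]-1.
\end{equation}

Say that $X$ \textit{agrees} with a node $w$ if Alice's pointers on the way to $w$ all lead towards $w$, and similarly for $Y$. Let $\alpha(w)$ and $\beta(w)$ be the probabilities of these two events. The path passes through $w$ exactly when both occur. Conditioning on this and moving to $w$ gives another state, with parameters $\Lambda_A(w)$, $\Lambda_B(w)$ and so on. Note that $\Lambda_A(w)$ depends only on the law of $X$ and is defined whenever $\alpha(w)>0$. Put
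\[ a(w)=\alpha(w)\Lambda_A(w),\qquad b(w)=\beta(w)\Lambda_B(w), \]
each read as $0$ when its first factor vanishes.

\begin{mylemma}\label{lem_descent}
Let $U=P_{\leq\ell}$, let $X^{\rm top}$ be Alice's pointers at depths less than $\ell$, and let sums range over the nodes of depth $\ell$. The following hold, also with the parties exchanged.
\begin{enumerate}[(a)]
\item $\sum a\leq\Lambda_A-\df(X^{\rm top})$ and $\E\Lambda_A(U)=\sum a\beta$.
\item If $\ell=2j$, then $\E\Lambda_A(U)\leq\Lambda_A\min\{1,(\Lambda_B+1)/j\}$.
\item $W\geq\sum\big(a(1-\beta)+b(1-\alpha)\big)$.
\end{enumerate}
\end{mylemma}
\begin{proof}
Let $X_w$ be the restriction of $X$ to the subtree of $w$. These subtrees are disjoint, so $\Lambda_A\geq\df(X^{\rm top})+\sum_w\df(X_w\mid X^{\rm top})$. Since $X^{\rm top}$ determines whether $X$ agrees with $w$, the term for $w$ is at least $a(w)$. Also $\Pr[U=w]=\alpha(w)\beta(w)$. This proves (a).

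When $\ell=2j$, agreeing with $w$ fixes $j$ of Bob's pointers. So $\beta(w)\leq(\Lambda_B+1)/j$ by \eqref{eq_fixed}, and (b) follows from (a).

Finally $\df(U)\leq\df(X^{\rm top})+\df(Y^{\rm top})$, so $\Lambda\geq\df(U)+\sum(a+b)$. On the other hand $D=\df(U)+\E D(U)\leq\df(U)+\sum(a\beta+b\alpha)$. Subtracting gives (c).
\end{proof}

The next lemma says that information about the path, unless it comes with much waste, consists mostly of knowing an initial segment.

\begin{mylemma}\label{lem_locate}
Let $\ell\geq0$ and $s\geq1$ be integers. If $D\geq\ell+3s$ and $\Lambda\leq s^2/2$, then some node $w$ of depth $\ell$ has $\Pr[P_{\leq\ell}\neq w]\leq4W\Lambda/s^2$.
\end{mylemma}
\begin{proof}
Apply Lemma \ref{lem_descent}(b) with $j=s$ to the state at each node of depth $\ell$. With sums over these nodes,
\[ D\leq\ell+2s+\E\Lambda(P_{\leq\ell+2s})\leq\ell+2s+\frac{2\sum ab+\Lambda}{s}. \]
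Hence $\sum ab\geq s^2/4$. Since $ab\leq(a+b)\min(a,b)$ and $\sum(a+b)\leq\Lambda$, some $w$ has $\min(a,b)\geq s^2/(4\Lambda)$. For this node, Lemma \ref{lem_descent}(c) gives $1-\alpha\beta\leq(1-\alpha)+(1-\beta)\leq4W\Lambda/s^2$.
\end{proof}

\subsection{The Potential}
Fix a large integer $k$, and cut the scheme into \textit{windows} of $k$ rounds, padding the last with idle rounds. Define
\[ \Psi=(1-k^{-2})|v|+\frac{\Lambda+D}{2},\qquad\theta=100\log k, \]
where $|v|$ is the depth of $v$ in the whole tree. Call a state \textit{normal} if $\Lambda\leq\theta$. The observer starts at the root with the uniform distribution, where $\Psi=0$. It learns only channel traffic and initial segments of the path. Thus $\Lambda=0$ in any state it reaches with $|v|\geq n$.

\begin{mylemma}\label{lem_normal}
From any such state, the observer can reach a normal state by adaptively learning a bounded number of further steps of the path, without increasing the expectation of $\Psi$.
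\end{mylemma}
\begin{proof}
It suffices to give, for a state with $\Lambda>\theta$, a move that increases $|v|$ and does not increase $\E\Psi$. Let $\lambda=\lceil4\log k\rceil+2$, so that $\theta\geq17\lambda+16$.

Suppose first that $\Lambda_A,\Lambda_B\geq\lambda$, and reveal one step. Say the pointer at $v$ is Alice's, and its less likely value has probability $p$. In expectation $D$ falls by $1-h(p)$. By Lemma \ref{lem_descent}(a), $\Lambda_A$ falls by at least $1-h(p)$ and $\Lambda_B$ by at least $p\Lambda_B$. The expected change in $\Psi$ is therefore at most
\[ h(p)-p\lambda/2-k^{-2}\leq\log(1+2^{-\lambda/2})-k^{-2}\leq0. \]

Otherwise, say $\Lambda_B<\lambda$, so that $\Lambda_A\geq16\lambda+16$. Reveal $4\lambda+4$ steps. In expectation $D$ and $\Lambda_B$ do not increase, and by Lemma \ref{lem_descent}(b) $\Lambda_A$ falls by at least half. The expected change in $\Psi$ is at most $4\lambda+4-\Lambda_A/4\leq0$.
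\end{proof}

In each window the observer learns a record that determines the channel outputs and keeps $x$ and $y$ independent. It may then learn some steps of the path. Call the expected increase in $\Psi$ the \textit{gain}. Learning a record $O$ and nothing more has gain
\begin{equation}\label{eq_gain}
\tfrac12\big(I(O;X,Y)+I(O;P)\big).
\end{equation}

\begin{mylemma}\label{lem_windows}
Suppose that in every window starting from a normal state, the observer can proceed with gain at most $G$. Then $C_I(V)\leq G/(k-1/k)$.
\end{mylemma}
\begin{proof}
Apply Lemma \ref{lem_normal} after each window. At the end $\E\Psi\leq\lceil N/k\rceil G$. Let $\zeta$ be the failure probability. Given all that the observer has learned, the two parties' outputs are independent. A fresh sample of Alice's output therefore equals Bob's output with probability at least $1-\zeta$, and so is correct with probability at least $1-2\zeta$. By Fano's inequality, the first $n$ steps of the path have conditional entropy at most $2\zeta n+1$. Hence
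\[ \E\Psi\geq(1-k^{-2})\,\E(|v|+D)\geq(1-k^{-2})(n-2\zeta n-1). \]
Let $n\to\infty$ and $\zeta\to0$.
\end{proof}

\subsection{Efficient Windows are Online Codes}\label{sec_online}
Consider a window of a binary scheme, starting from a normal state. Let $T\in\{0,1\}^k$ be its transcript when no bit in the window is flipped, and put
\[ r=k-I(T;P),\qquad s=\lceil k^{0.8}\rceil. \]
For $\pi\in\{0,1\}^t$ let $p(\pi)=\Pr[T_{\leq t}=\pi]$. When $p(\pi)>0$, write $\Lambda(\pi),D(\pi),W(\pi)$ for the parameters of the state conditioned on $T_{\leq t}=\pi$. For $t\geq4s$, call such a $\pi$ \textit{sharp} if $W(\pi)\leq k^{0.3}$ and there is a node $w(\pi)$ of depth $t-4s$ with
\[ \Pr[P\text{ passes through }w(\pi)\mid T_{\leq t}=\pi]\geq1-8k^{-0.3}. \]
For other $\pi$, let $w(\pi)$ be an arbitrary node of that depth.

\begin{mylemma}\label{lem_online}
Suppose $r\leq k^{0.1}$, and let $t\leq k$. Then, with absolute implied constants:
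\begin{enumerate}[(a)]
\item $\E(\Lambda(T_{\leq t})-t)^+\leq\theta+2$.
\item If $t\geq4s$, then $T_{\leq t}$ is sharp with probability $1-O(k^{-0.2})$.
\item $H(P_{\leq t}\mid T_{\leq t})=O(s)$ and $H(T_{\leq t}\mid P_{\leq t})=O(s)$.
\end{enumerate}
\end{mylemma}
\begin{proof}
If $f$ is the density of a random string $S$ relative to uniform, then $z\log(1/z)\leq1$ gives
\begin{equation}\label{eq_density}
\E(-\log f(S))^+\leq1,\qquad\E(\log f(S))^+\leq\df(S)+1.
\end{equation}
Let $f$ be the density of $(X,Y)$. Its density given $T_{\leq t}=\pi$ is at most $f/p(\pi)$. So
\[ \Lambda(\pi)-t\leq\E[\log f(X,Y)\mid T_{\leq t}=\pi]-\log(2^tp(\pi)), \]
and (a) follows by applying \eqref{eq_density} to $(X,Y)$ and to $T_{\leq t}$.

We have $\E D(T_{\leq t})\geq I(T_{\leq t};P)\geq t-r$ and $\E\Lambda(T_{\leq t})\leq t+\theta$. Thus $\E W(T_{\leq t})\leq r+\theta$. Since $D\leq\Lambda$, (a) also gives $\E(t-D(T_{\leq t}))^+\leq r+\theta+2$. By Markov's inequality, with probability $1-O(k^{-0.2})$ the conditioned state has $W\leq k^{0.3}$, $\Lambda\leq2k$ and $D\geq t-s$. Lemma \ref{lem_locate} with $\ell=t-4s$ now gives (b).

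The first bound in (c) is trivial for $t<4s$, and otherwise follows from (b) and Fano's inequality. The second follows from the first because $H(T_{\leq t})\leq t\leq H(P_{\leq t})+\theta$.
\end{proof}

\noindent\textbf{Splicing Transcripts:} A party's \textit{view} is the string of bits it has sent and received in the window. Let $p_A(\pi)$ be the probability over $x$ that Alice sends the bits of $\pi$ in her rounds if she receives the bits of $\pi$ in Bob's. Define $p_B$ likewise, so that $p=p_Ap_B$. Under the noise pattern $\pi\oplus\pi'$, Alice has view $\pi$ and Bob has view $\pi'$ with probability $p_A(\pi)p_B(\pi')$. Suppose $p(\pi),p(\pi')>0$. Given these views, $x$ and $y$ are independent, $x$ has the law it has after the noiseless transcript $\pi$, and $y$ has the law it has after the noiseless transcript $\pi'$. We call this state the \textit{splice} of $\pi$ and $\pi'$.

\section{The Sharp Converse}\label{sec_converse}
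Let $\eps$ be small, and set
\[ k=\lceil\eps^{-0.51}\rceil,\qquad g=\lceil k^{0.9}\rceil. \]
Let $L$ be the largest integer with $\eps L(L+1)/2\leq1$. Then $L=\sqrt{2/\eps}-O(1)$ and $s\ll g\ll L\ll k$.

Fix a window starting from a normal state. The observer first learns the noise pattern of the window, which does not change the state. It then learns the $k$ bits sent. For a given pattern, call $k$ minus the gain the \textit{loss}. By \eqref{eq_gain}, the observer can always ensure a nonnegative loss. With $T$ and $r$ as in \S\ref{sec_online}, define the redundancies
\[ \rho_j=1-H(T_j\mid T_{<j}),\qquad\rho=\sum_{j=1}^k\rho_j=k-H(T)\leq r. \]
By \eqref{eq_gain}, the loss when no bit is flipped is at least
\begin{equation}\label{eq_noiseless}
(\rho+r)/2\geq\max(\rho,r/2).
\end{equation}
We will show that the loss, averaged over the noise, is at least $k\sqrt{2\eps}\,(1-O(\eps^{0.01}))$. If $r>k^{0.1}$ this follows from \eqref{eq_noiseless}, since $k\eps=o(1)$ and $k\sqrt\eps=o(k^{0.1})$. So assume $r\leq k^{0.1}$.

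\subsection{The Price of Noticing an Error}
\begin{mylemma}\label{lem_overlap}
Let $i\leq t\leq k$, and let $S\subseteq\{0,1\}^t$ satisfy $\Pr[T_{\leq t}\notin S]\leq\eta$. If round $i$ alone is flipped, then both views after $t$ rounds lie in $S$ with probability at least
\[ 1-\sum_{j=i}^t\rho_j-2\sqrt\eta. \]
\end{mylemma}
\begin{proof}
Write $\pi'$ for $\pi$ with bit $i$ flipped. The probability in question is the sum of $p_A(\pi)p_B(\pi')$ over those $\pi$ with $\pi,\pi'\in S$. The terms for $\pi$ and $\pi'$ have product $p(\pi)p(\pi')$. By the inequality of arithmetic and geometric means, followed by Cauchy-Schwarz, the probability is at least
\[ \sum_{\pi:\ \pi,\pi'\in S}\sqrt{p(\pi)p(\pi')}\ \geq\ \sum_{\pi\in\{0,1\}^t}\sqrt{p(\pi)p(\pi')}-2\sqrt\eta. \]
Let $q$ be the conditional probability that $T_i=1$ given the other bits of $T_{\leq t}$. The last sum equals $\E\,2\sqrt{q(1-q)}$. By the inequality $2\sqrt{q(1-q)}\geq h(q)$ (see \cite{lin}), it is at least
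\[ H(T_i\mid T_{<i},T_{i+1},\ldots,T_t)\geq H(T_i,\ldots,T_t\mid T_{<i})-(t-i)=1-\sum_{j=i}^t\rho_j.\qedhere \]
\end{proof}

\subsection{An Unnoticed Error Derails Both Parties}
Put $\eta_i=H(T_i\mid T_{<i},P_{\leq i+g})$. On an interval of at most $g$ indices ending at $t$, the $\eta_i$ sum to at most $H(T_{\leq t}\mid P_{\leq t})$, which is $O(s)$ by Lemma \ref{lem_online}(c). Hence $\sum_i\eta_i=O(sk/g)=O(k^{0.9})$, and
\begin{equation}\label{eq_eta}
\sum_{i=1}^k\sqrt{\eta_i}=O(k^{0.95}).
\end{equation}

Fix $i\leq k-L$, and suppose that round $i$ alone is flipped. Let $m=i+3g$ and $U=P_{\leq m}$. For $m+4s<t\leq k$, let $\pi$ and $\pi'$ be the views of Alice and Bob after $t$ rounds. Let $E_t$ be the event that $X$ agrees with $w(\pi)$, $Y$ agrees with $w(\pi')$, and neither of these nodes lies in the subtree of $U$.

\begin{mylemma}\label{lem_derail}
$\Pr[E_t]\geq1-\sum_{j=i}^t\rho_j-2\sqrt{\eta_i}-O(k^{-0.1})$.
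\end{mylemma}
\begin{proof}
Since $\min(q,1-q)\leq h(q)$, there is a function $\phi$ with $\Pr[T_i\neq\phi(T_{<i},P_{\leq i+g})]\leq\eta_i$. Let $S$ be the set of sharp $\pi\in\{0,1\}^t$ with
\[ \pi_i=\phi(\pi_{<i},w(\pi)_{\leq i+g}). \]
By Lemma \ref{lem_online}(b), $\Pr[T_{\leq t}\notin S]\leq\eta_i+O(k^{-0.2})$. By Lemma \ref{lem_overlap}, it remains to show that $E_t$ has probability $1-O(k^{-0.3})$ in the splice of any $\pi,\pi'\in S$ that differ only at $i$.

Write $w=w(\pi)$ and $w'=w(\pi')$. By sharpness, $X$ agrees with $w$ and $Y$ agrees with $w'$, except with probability $16k^{-0.3}$. Since $\pi_{<i}=\pi'_{<i}$ and $\pi_i\neq\pi'_i$, the nodes $w$ and $w'$ have different ancestors at depth $i+g$.

Now consider the state after the noiseless transcript $\pi'$, in which $Y$ has the same law as in the splice. The event that $P$ passes through $w'$ and $Y$ agrees with $w_{\leq m}$ fixes $g$ off-path pointers, namely Bob's pointers along $w$ at depths in $[i+g,m)$. By \eqref{eq_waste} and sharpness,
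\[ \Pr[Y\text{ agrees with }w_{\leq m}]\leq8k^{-0.3}+(k^{0.3}+1)/g=O(k^{-0.3}). \]
So in the splice, $U=w_{\leq m}$ has probability $O(k^{-0.3})$. The same holds for $U=w'_{\leq m}$, by exchanging the parties.
\end{proof}

\begin{mylemma}\label{lem_loss}
If round $i\leq k-L$ alone is flipped, the observer can ensure a loss of at least
\[ \sum_{t=i}^{i+L-1}\Big(1-\sum_{j=i}^t\rho_j\Big)-O\big(g+L\sqrt{\eta_i}+Lk^{-0.1}\big). \]
\end{mylemma}
\begin{proof}
Let $O$ be the $k$ bits sent. The observer learns $O$ and then $U$. The pair $(X,Y)$ is equivalent to $(U,Z_{\rm in},Z_{\rm out})$, where $Z_{\rm in}$ lists the pointers in the subtree of $U$, and $Z_{\rm out}$ lists those that are neither in this subtree nor on the way to it. The gain is at most $m+\df(Z_{\rm in}\mid U,O)$. By the chain rule,
\[ \theta+k\geq\df(X,Y\mid O)\geq m-H(U\mid O)+\df(Z_{\rm in}\mid U,O)+\df(Z_{\rm out}\mid U,O). \]
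The loss is therefore at least
\[ \df(Z_{\rm out}\mid U,O)-H(U\mid O)-\theta. \]
Since $O_{<i}=T_{<i}$, Lemma \ref{lem_online}(c) gives $H(U\mid O)\leq O(s)+3g+1=O(g)$.

Let $M$ be the largest $t$ for which $E_t$ occurs, and let $M=m+4s$ if there is none. The record $O$ determines both views. So $(U,O,M)$ determines one pointer of $Z_{\rm out}$ at each depth in $[m,M-4s)$: it lies along $w(\pi)$ at Alice's depths and along $w(\pi')$ at Bob's, where $\pi,\pi'$ are the views after $M$ rounds. As $H(M)\leq\log k$,
\[ \df(Z_{\rm out}\mid U,O)\geq\E(M-m-4s)-\log k\geq\sum_{t=m+4s+1}^{i+L-1}\Pr[E_t]-\log k. \]
Apply Lemma \ref{lem_derail}. The claimed sum has $O(g)$ further terms, those with $t\leq m+4s$, and each is at most $1$.
\end{proof}

\subsection{Balancing Redundancy against Delay}
\begin{proof}[Proof of the upper bound in Theorem \ref{thm_main}]
Let $\Delta_i$ be the larger of $0$ and the bound in Lemma \ref{lem_loss}. An index $j$ lies in at most $L(L+1)/2\leq1/\eps$ intervals $[i,t]$ with $t-i<L$. Summing over $i$ and using \eqref{eq_eta},
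\[ \sum_{i=1}^{k-L}\Delta_i\geq(k-L)L-\frac{\rho}{\eps}-O(kg+Lk^{0.95})=kL\big(1-O(\eps^{0.01})\big)-\frac\rho\eps. \]
The pattern with no flip has probability $(1-\eps)^k$ and loss at least $\rho$. Each pattern with one flip has probability at least $\eps(1-\eps)^k$, and all losses are nonnegative. So the average loss is at least
\[ (1-\eps)^k\Big(\rho+\eps\sum_i\Delta_i\Big)\geq(1-\eps)^k\,\eps kL\big(1-O(\eps^{0.01})\big)=k\sqrt{2\eps}\,\big(1-O(\eps^{0.01})\big). \]
The redundancy $\rho$ has cancelled. Lemma \ref{lem_windows} now gives $C_I(\eps)\leq1-\sqrt{2\eps}+O(\eps^{0.51})$.
\end{proof}

\section{The Matching Scheme}\label{sec_scheme}
To meet the converse, one bit per block must detect any single error, the verdict must cost almost nothing, and only the rounds after the error may be repeated. We arrange this over short stretches, which are then joined by recursive checking. In this section $\eps\leq1/10$, the inputs are arbitrary, and pointers at depth $n$ or more are taken to be $0$.

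\begin{mydef}(\textit{Steps})
A step of length $k$ is a procedure of $k$ rounds with a fixed speaking order, started at a node of even depth. Each party outputs a path from that node, of even length at most $k$, that agrees with its own pointers. If the two outputs are equal, they are correct, and their length is the progress. Otherwise the progress is $0$. The step has yield $R$ if the expected progress is at least $Rk$ for all inputs and starting nodes.
\end{mydef}

\begin{mylemma}\label{lem_boot}
A step of sufficiently large length $k$ and yield $R\geq1/2$ gives schemes of rate $R-O((\log k)/k)$ with vanishing failure probability.
\end{mylemma}
\begin{proof}
For $q\geq k$, the parties can compare their outputs in $O(\log q)$ rounds so that both reach the right verdict, except with probability $q^{-3}$. To do so, Alice sends a random polynomial fingerprint of $O(\log q)$ bits and Bob returns the verdict. Each message is protected by a block code of relative distance $1/4$ and length $\Theta(\log q)$. To \textit{chain} steps, we compare after each one, and a party advances along its output only if its verdict is that the outputs are equal.

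Chain $k$ steps, with $q=k$. This is a step of length $k^2+O(k\log k)$. Except with probability $k^{-2}$ it behaves as if the comparisons were perfect, so its expected progress is at least $Rk^2-1$. Its yield is thus $R-O((\log k)/k)$. Iterating gives steps of lengths $k_j$ with $k_j^2\leq k_{j+1}\leq2k_j^2$. The losses decrease at least geometrically, so all of these steps have yield $R'=R-O((\log k)/k)$.

For large $n$, take the last $k_j\leq n^{1/3}$, so that $k_j=\Omega(n^{1/6})$. Chain $\lceil(n+n^{0.9})/(R'k_j)\rceil$ such steps, with $q=n$. By a union bound and Azuma's inequality, with probability $1-o(1)$ all verdicts are right and the total progress is at least $n$. The number of rounds is $n/R'+o(n)$.
\end{proof}

\noindent\textbf{The Basic Step:} Let $L=2\lceil(2\eps)^{-1/2}\rceil$, $K=\lceil\eps^{-1/6}\rceil$ and $b=\lceil\log(1/\eps)\rceil$. Alice first sends a uniformly random flag $F\in\{0,1\}^b$. There follow $K$ blocks. Each consists of $L$ alternating rounds and one more round, in which Alice sends the parity of these $L$ bits as she saw them. The step ends with $6b$ alternating rounds. Its length is $k=K(L+1)+7b=\Theta(\eps^{-2/3})$.

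In the alternating rounds the parties follow their pointers, except during a repair. A repair occupies the $6b$ rounds after a parity bit, in three parts of $2b$ rounds each.
\begin{enumerate}[(1)]
\item If the parity does not match his view of the block, Bob starts a repair by sending $F$. Alice joins the repair if the first $b$ bits that she receives after the parity bit equal $F$.
\item Alice sends the bitwise XOR of the positions in $\{1,\ldots,L\}$, written in binary, at which her view of the block has a $1$.
\item Bob computes the same quantity for his view and returns the XOR of the two. If the views differ in one position, this is that position.
\end{enumerate}
Each party then cuts its path back to the last even depth before the indicated bit, or to the start of the step if the position is invalid. It resumes from there, and ignores parities and flags for the rest of the step.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm_main}]
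Discard the following events.
\begin{itemize}
\item Two or more bits of the step are flipped. This has probability at most $(k\eps)^2=O(\eps^{2/3})$.
\item A flip hits the initial transmission of $F$, a parity bit, the first $2b$ rounds of a block, or the last $6b$ rounds. This has probability $O(Kb\eps)$.
\item For some $j\leq K$, the $b$ pointers of Bob that follow the first $jL$ steps of the true path spell $F$. This has probability at most $K2^{-b}\leq K\eps$.
\end{itemize}
Together they have probability $O(\eps^{2/3})$. Outside them, the progress is at least $KL$ if there is no flip. If position $j$ of some block is flipped, both parties carry out the repair after that block, and the progress is at least $KL-(L-j)-O(b)$. Each position is flipped with probability $\eps$, so the expected progress is at least
\[ KL\big(1-\eps L/2-O(\eps b)-O(\eps^{2/3})\big). \]
Dividing by $k$, the yield is
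\[ 1-\frac1L-\frac{\eps L}2-O(\eps^{2/3}b)=1-\sqrt{2\eps}-O\big(\eps^{2/3}\log(1/\eps)\big). \]
Lemma \ref{lem_boot} gives the stated rate. Its block codes have length $O(\log n)$, so they can be constructed greedily and decoded by exhaustive search. Given access to the pointers, the scheme therefore runs in polynomial time.
\end{proof}

\section{A Gap from Dispersion}\label{sec_gap}
Let $V(o\mid z)$ be a channel with finite alphabets and Shannon capacity $C>0$. Let $Q$ be its capacity achieving output distribution, which is unique. Put $\iota(z,o)=\log(V(o\mid z)/Q(o))$, and let $c(z)$ and $\sigma^2(z)$ be the mean and variance of $\iota(z,o)$ when $o$ is drawn from $V(\cdot\mid z)$. It is standard that $c(z)\leq C$ for all $z$, with equality on the support of every capacity achieving input distribution \cite[\S4.5]{gal}. The dispersion is the minimum of $\E\sigma^2(z)$ over these input distributions (it is called $V_{\min}$ in \cite{ppv}).

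A binary input channel with $0<C<1$ has positive dispersion. Otherwise, as both letters are used, $V(o\mid z)=2^CQ(o)$ whenever $V(o\mid z)>0$. Since $C<1$, some $o$ is reachable from both letters. Averaging over the letters then gives $Q(o)=2^CQ(o)$, contradicting $C>0$.

\begin{proof}[Proof of Theorem \ref{thm_gap}]
Constants here depend on $V$. Fix a window starting from a normal state, with channel inputs $Z_1,\ldots,Z_k$ and outputs $O=(O_1,\ldots,O_k)$. The observer learns only $O$. Even with feedback, the likelihood of $O$ is a function of $x$ times a function of $y$, so this leaves a state. As the channel is memoryless,
\begin{equation}\label{eq_memoryless}
I(O;P)\leq I(O;X,Y)\leq\sum_tI(Z_t;O_t)\leq\sum_t\E c(Z_t)\leq kC.
\end{equation}
We claim that $I(O;P)\leq kC-1$ once $k$ is large. Then the gain is at most $kC-1/2$, and Lemma \ref{lem_windows} gives $C_I(V)\leq(kC-1/2)/(k-1/k)<C$.

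Suppose instead that $I(O;P)>kC-1$. Let $S_A$ and $S_B$ be the sums of $\iota(Z_t,O_t)$ over Alice's and Bob's rounds respectively. We derive two incompatible estimates for $\E|S_A-S_B|$.\\

\noindent\textit{The two sums are close.} Apply Lemma \ref{lem_normal} after $O$ is learned. Let $U$ be the part of $P$ that it reveals, and let $d=|U|$. The final state has $D\leq\theta$, so the chain rule gives
\[ kC-1\leq\df(P\mid O)\leq\E d-H(U\mid O)+\theta. \]
The bound on the potential gives $(1-k^{-2})\E d\leq kC+\theta$. Hence
\begin{equation}\label{eq_depth}
\E d\geq kC-\theta-1,\qquad H(U\mid O)=O(\theta).
\end{equation}

Let $f$ be the density of $X$ relative to uniform, and let $q(u\mid o)=\Pr[U=u\mid O=o]$. Consider a modified experiment in which the outputs in Alice's rounds are drawn from $Q$. In it $O$ is independent of $X$. On the support of the true experiment, the ratio of true to modified probabilities is $2^{S_A}$. Agreeing with $u$ fixes at least $\lfloor|u|/2\rfloor$ of Alice's pointers, and $X$ agrees with $U$. Writing $\E'$ for expectation in the modified experiment,
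\[ \E\left[\frac{2^{\lfloor d/2\rfloor-S_A}\,q(U\mid O)}{f(X)}\right]\leq\E'\left[\sum_uq(u\mid O)\,\frac{2^{\lfloor|u|/2\rfloor}\,\mathbf 1[X\text{ agrees with }u]}{f(X)}\right]\leq1. \]
Since $\xi^+\leq2^\xi$ for all real $\xi$, this together with \eqref{eq_density} and \eqref{eq_depth} gives
\[ \E(d/2-S_A)^+\leq2+\E(\log f(X))^++H(U\mid O)=O(\theta). \]
The same holds for $S_B$. Moreover $\E(S_A+S_B-d)\leq\theta+1$, by \eqref{eq_memoryless} and \eqref{eq_depth}. It follows that $\E|S_A-d/2|+\E|S_B-d/2|=O(\theta)$, and so $\E|S_A-S_B|=O(\log k)$.\\

\noindent\textit{The two sums are far apart.} Let $M=\sum_t\pm(\iota(Z_t,O_t)-c(Z_t))$, with the plus sign in Alice's rounds. This is a sum of bounded martingale differences, so $\E M^4=O(k^2)$ by Azuma's inequality. By compactness there is a $\gamma>0$ such that every input distribution with mutual information at least $C-\gamma$ has $\E\sigma^2\geq\gamma$. By \eqref{eq_memoryless}, this applies to all but at most $1/\gamma$ of the $Z_t$. Hence $\E M^2=\sum_t\E\sigma^2(Z_t)=\Omega(k)$, and H\"older's inequality gives $\E|M|=\Omega(\sqrt k)$.

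By \eqref{eq_memoryless} again, $\sum_t\E(C-c(Z_t))\leq1$. As the speaking order is fixed, there is thus a number $\mu$ with $\E|S_A-S_B-M-\mu|\leq1$. Since $\E M=0$, we have $\E|M+\mu|\geq\E|M|/2$. So $\E|S_A-S_B|=\Omega(\sqrt k)$, which is a contradiction for large $k$.
\end{proof}

\section{Deterministic Schemes and Sphere Packing}\label{sec_det}
One bit of redundancy exposes a random flip. We now show that $\log k$ bits of redundancy in a window do not expose a constant number of well chosen flips.

\begin{mylemma}\label{lem_attack}
There is an absolute constant $q$ for which the following holds for large $k$. If a window starting from a normal state has $r\leq\theta$, then it has two noiseless transcripts of positive probability, at Hamming distance at most $2q$, whose splice has $(\Lambda+D)/2\leq0.91k$.
\end{mylemma}
\begin{proof}
Let $j=\lfloor\sqrt k\rfloor$, $\ell=\lfloor k/4\rfloor$ and $U=P_{\leq2\ell}$. The function $\varphi(z)=z\min\{1,(z+1)/\ell\}$ is increasing and $2$-Lipschitz for $z\geq0$, and $\varphi(j)=O(1)$. Since $H(T\mid P)\leq r$, Lemmas \ref{lem_descent}(b) and \ref{lem_online}(a) give
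\begin{align*}
H(T_{\leq j}\mid U)&=H(T_{\leq j}\mid P)+I(T_{\leq j};P\mid U)\\
&\leq r+\E\varphi(\Lambda(T_{\leq j}))\leq r+\varphi(j)+2(\theta+2)\leq4\theta.
\end{align*}
For $\pi\in\{0,1\}^k$ put $u(\pi)=w(\pi)_{\leq2\ell}$. Call $\pi$ \textit{good} if it is sharp and
\[ \Lambda(\pi)\leq1.01k,\qquad p(\pi)\leq2^{20\theta-k},\qquad\Pr[T_{\leq j}=\pi_{\leq j}\mid U=u(\pi)]\geq2^{-40\theta}. \]
By Lemma \ref{lem_online}, with probability $1-o(1)$ the transcript $T$ is sharp, satisfies the first condition, and has $u(T)=U$. By \eqref{eq_density} and Markov's inequality, the second condition fails with probability at most $(\theta+1)/(20\theta)$. By the entropy bound above, the third fails with probability at most $1/10+o(1)$. So $T$ is good with probability at least $1/2$, and there are at least $2^{k-20\theta-1}$ good strings.

For a center in $\{0,1\}^k$, consider the sphere of strings obtained by flipping exactly $q$ of its first $j$ bits. Take $q=12001$, so that $\binom jq>2k^{6000}=2^{60\theta+1}$ for large $k$. Averaging over centers, some sphere contains more than $2^{40\theta}$ good strings. They have distinct prefixes of length $j$, so by the third condition they cannot all have the same $u(\pi)$. We obtain good $\pi,\pi'$ at distance at most $2q$ with $u(\pi)\neq u(\pi')$.

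The values of $\Lambda$ in the two splices, of $\pi$ with $\pi'$ and of $\pi'$ with $\pi$, sum to $\Lambda(\pi)+\Lambda(\pi')$. So one of them, say the first, has $\Lambda\leq1.01k$. In it, $X$ agrees with $w(\pi)$ and $Y$ with $w(\pi')$ with probability $1-o(1)$. Every path avoids $u(\pi)$ or $u(\pi')$, so this event always fixes $k/4-O(s)$ off-path pointers. By \eqref{eq_waste}, $W\geq k/5$. Hence $(\Lambda+D)/2=\Lambda-W/2\leq0.91k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_det}]
The lower bound is the theorem of Cohen and Samocha \cite{cs} quoted in the introduction. For the upper bound, let $k=\lceil\sqrt{\log(1/\eps)/\eps}\,\rceil$. We build one execution of the scheme, window by window. The state is always uniform on a nonempty rectangle of inputs that produce the chosen views under the chosen noise.

If the window has $r\leq\theta$ and at least $2q$ of the $\eps N$ flips remain, choose the views given by Lemma \ref{lem_attack}. Then $\Psi$ increases by at most $0.91k$. Otherwise flip nothing, and choose a transcript for which $\Psi$ increases by at most its average. By \eqref{eq_gain}, this increase is at most $k-r/2$. After each window, choose an outcome of Lemma \ref{lem_normal} that does not increase $\Psi$.

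Either every window increases $\Psi$ by at most $k-\theta/2$, or Lemma \ref{lem_attack} is used at least $\lfloor\eps N/(2q)\rfloor$ times. No window increases $\Psi$ by more than $k$. So at the end
\[ \Psi\leq N+k-\min\left\{\frac{\theta N}{2k},\ 0.09k\left\lfloor\frac{\eps N}{2q}\right\rfloor\right\}\leq N\Big(1-\Omega\big(\sqrt{\eps\log(1/\eps)}\big)\Big)+O(k). \]
The scheme is correct on the whole final rectangle. There Alice's output depends only on $x$ and Bob's only on $y$, so the first $n$ steps of the path are constant. Hence $\Psi\geq(1-k^{-2})n$. Since $k^{-2}\leq\eps$, letting $n\to\infty$ completes the proof.
\end{proof}

\end{document}
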